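\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Exp}{\mathrm{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\clip}{clip}

\begin{document}

\title{Asynchronous Byzantine Agreement with Optimal Resilience\\ in a Near-Quadratic Number of Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Agreement among $n$ players in an asynchronous network is studied in the full-information model, where a computationally unbounded adversary sees every coin toss, schedules all messages, and adaptively corrupts up to $f$ players. At the optimal resilience, $n=3f+1$, the best published protocol has expected latency $\tilde O(n^{12})$. We show that $\tilde O(n^2)$ rounds suffice for every $f<n/3$. The proposed protocol never errs, terminates with probability one, needs polynomial local computation, and never waits for more than $n-f$ players. It maintains a semidefinite relaxation of the unknown set of good players, from which every player extracts a committee of coin tossers. The competing committees meet in a knockout tournament that they referee themselves. We prove that each tournament either produces agreement or supplies evidence that improves the relaxation, and that the second outcome can occur only $\tilde O(n)$ times in a row, except with exponentially small probability. The same bound holds for agreement on a core set of $n-f$ inputs.
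\end{abstract}

\section{Introduction}
Consider a network of $n$ players that must reach a common decision, although messages can be delayed arbitrarily and up to $f$ players may behave maliciously. This is the Byzantine agreement problem \cite{PSL}, which underlies replicated databases, distributed ledgers and secure multiparty computation. In an asynchronous network it has no deterministic solution \cite{FLP}, and no solution at all if $f\geq n/3$ \cite{BT}. We study it in the \emph{full-information} model with an \emph{adaptive} adversary. There is no cryptography and there are no private channels, and the adversary chooses whom to corrupt while watching all coin tosses.

The first solutions in this model are due to Ben-Or \cite{BenOr} and Bracha \cite{Bracha}. The latter tolerates every $f<n/3$, but both take exponential expected time when $f$ is proportional to $n$.

Later works obtain polynomial latency by testing the coin tosses of the players for fraud. King and Saia \cite{KS} achieve latency $\tilde O(n^{5/2})$ for $f<n/400$ with exponential local computation, and $O(n^3)$ for $f$ up to roughly $n/10^9$ with polynomial local computation. Here $\tilde O$ hides powers of $\log n$. Huang, Pettie and Zhu \cite{HPZ22} achieve $\tilde O(n^4/\epsilon^4)$ for $n=(4+\epsilon)f$.

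To our knowledge, the only published polynomial bound at the optimal resilience is in their subsequent work \cite{HPZ}. It is $\tilde O(n^4/\epsilon^8)$ for $n=(3+\epsilon)f$, which becomes $\tilde O(n^{12})$ when $n=3f+1$. The dependence on $\epsilon$ has a clear source. The adversary can silence $f$ good players, leaving $f+1$ good players against $f$ corrupt ones. A suspicious correlation between two players shows that one of them is corrupt, but not which, so the protocol reduces the weights of both. This has to be done with very high precision, or else the majority of one is lost. It has remained open whether optimal resilience can be had at a cost comparable to that of the protocols with small resilience.

We answer this question affirmatively. Specifically, we give a protocol for every $f<n/3$ whose expected number of rounds, and hence expected latency, is
\[
O(n^2\log^{23}n),
\]
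with polynomial local computation. This improves all the polynomial bounds above, each in its own range of resilience. The best published lower bound that we know of is $\Omega(n)$ \cite{Aspnes,AC}, and we do not prove a matching one.

Our protocol never discards a player. It keeps a positive semidefinite matrix $P$, in which $P_{ij}$ plays the role of the probability that $i$ and $j$ are both good. We show that, even when $n=3f+1$, there is a \emph{committee} of $f+\Omega(n/\log n)$ players within which all entries of $P$ are $\Omega(1/\log n)$. Such a committee is too large to be silenced, and any manipulation of its coin is informative about $P$.

However, the committee is a discontinuous function of $P$, and the players agree on $P$ only approximately. Choosing a committee is therefore itself an agreement problem. We break this circle with a knockout tournament among the committees proposed by all players, in which each match is refereed by one of its two contestants. If the tournament has no undisputed winner, then a noticeable share of the matches had an undisputed referee and were manipulated. These matches provide the evidence that updates $P$.

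Several ingredients are borrowed. Fraud detection and the one-toss-at-a-time ``blackboard'' come from \cite{KS}. Pairwise statistics, truncated sums, and the addition of a bias to the sum of the tosses come from \cite{HPZ22,HPZ}. We use Bracha's broadcast and validation \cite{Bracha} in the graph form of \cite{Aleph,DAG}, together with the common core \cite{CR}, approximate agreement \cite{DLPSW}, commit-adopt \cite{Gafni} and binding \cite{ABY}. The rounding of $P$ adapts arguments developed for vertex cover \cite{BE,MS,Karakostas}. The update of $P$ is the matrix multiplicative weights method \cite{TRW,AK} with a second-order correction as in \cite{CMS,SL}. Tournaments are a standard way to reduce a many-valued choice to binary ones.

A related body of work weakens the adversary. Efficient asynchronous protocols are known with private channels \cite{CR,ADH}, with cryptography \cite{CKS}, and against non-adaptive corruption \cite{Kapron}. The last of these also uses committees, but small ones, which an adaptive adversary could corrupt entirely. For recent work on lower bounds against adaptive full-information adversaries, see \cite{Efron}.

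Section \ref{sec:problem} states the problem. Section \ref{sec:graph} develops the communication primitives, and Section \ref{sec:committee} shows how to select and test a committee. Section \ref{sec:protocol} presents the protocol and the main theorem, and Section \ref{sec:conclusion} lists open questions. The longer proofs are in the appendices.

\section{Problem formulation}\label{sec:problem}
The players are indexed by $[n]:=\{1,\ldots,n\}$, where $n\geq4$. Since the adversary need not use all its corruptions, we set
\[
f:=\lfloor (n-1)/3\rfloor,\qquad g:=n-f.
\]

\subsection{The network and the adversary}
Any two players share an authenticated channel, and each player can toss fair coins. The adversary knows the entire past of the execution, but not the outcomes of future tosses. It decides when each message arrives. At any moment it may corrupt a player, up to a total of $f$, and it then controls that player and its undelivered messages. A player that is never corrupted is \emph{good}. Every message between good players eventually arrives. \emph{Latency} is the time until all good players decide, when these messages take at most one time unit and local computation is instantaneous.

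\subsection{Agreement}
Each player has an input. In \emph{agreement on a core set} \cite{BCG}, all good players must output the same list of $g$ pairs $(i,c_i)$ with distinct indices, where $c_i$ is the input of $i$ whenever $i$ is good. In \emph{binary agreement}, the inputs are bits, and all good players must output the same bit, which must be the input of some good player. The second problem reduces to the first without communication, because a most frequent bit of the list occurs more than $f$ times. We require correct outputs in every execution, and termination with probability one.

\subsection{Broadcast and rounds}
We use Bracha's \emph{reliable broadcast} \cite{Bracha}, a deterministic protocol for $f<n/3$ in which each good player sends $O(n)$ messages and delivers at most one value. If the sender is good, then all good players deliver its value within $O(1)$ time. For any sender, if some good player delivers a value, then all good players deliver the same value within $O(1)$ further time.

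In a \emph{round}, each player makes one reliable broadcast, and it proceeds once it has accepted $g$ broadcasts of that round. Our objective is to bound the number of rounds against every adversary. This also bounds the latency and the number of messages.

\subsection{Notation and parameters}
For vectors, $|\cdot|$ is the Euclidean norm and $\one_G$ is the indicator of $G\subseteq[n]$. For real symmetric matrices, $\ip AB:=\tr(AB)$, and $\|\cdot\|$, $\|\cdot\|_1$ are the operator and trace norms. We write $\clip(z):=\max\{-1,\min\{1,z\}\}$. Throughout,
\begin{equation}\label{eq:param}
\begin{gathered}
h:=\lceil\log_2 n\rceil,\qquad \Lambda:=10^5h,\qquad m:=n\Lambda^6,\qquad R:=\Lambda^6,\qquad N:=n\Lambda^{10},\\
\kappa:=(nm)^{-1/2}=\Lambda^{-3}/n,\qquad \eta:=\Lambda^{-7},\qquad \delta:=(n\Lambda)^{-14},\qquad J:=\lceil\log_2(4/\delta)\rceil .
\end{gathered}
\end{equation}
These values are chosen for ease of verification and are not optimized.

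\section{The communication graph}\label{sec:graph}
\subsection{Vertices}
The broadcast of player $i$ in round $r$ is called the \emph{vertex} $(i,r)$. A vertex of round $0$ contains the input of its author. For $r\geq1$, a vertex names exactly $g$ vertices of round $r-1$ as its \emph{parents}, one of which is $(i,r-1)$, and it contains $n$ signs in $\{-1,1\}$.

A player \emph{accepts} a delivered vertex of this form once it has accepted all its parents. Player $i$ creates $(i,r)$ as soon as it has accepted $(i,r-1)$ and $g-1$ other vertices of round $r-1$. It first fixes the parents, and then draws the signs independently and uniformly. A player joins the broadcasts of a round $r\geq 1$ once it has accepted $g$ vertices of round $r-1$, and stores their messages until then.

A vertex is \emph{valid} if some good player eventually accepts it. This includes vertices of corrupted players and vertices that appear very late. The \emph{past} of a vertex consists of itself and its ancestors.

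\begin{lemma}\label{lem:valid}
There is at most one valid vertex for each pair $(i,r)$. All vertices of good players are valid, and every valid vertex is eventually accepted by all good players. As long as no good player has stopped creating vertices, all good players reach round $r$ within $O(r+1)$ time.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:graph}.
\end{IEEEproof}

Nothing else is communicated. Every variable of the protocol is attached to a vertex and is a deterministic function of its past. Hence, anyone who accepts a vertex can evaluate its variables, and a corrupted player can choose only its input, its parents and its signs. Unless stated otherwise, a vertex inherits each variable from the previous vertex of its author.

\subsection{Averaging and filtering}
In an \emph{averaging round}, a vertex sets a variable to the mean of its values at the parents. In a \emph{filtering round}, a vertex holds a value $c$ if all its parents hold $c$, and otherwise holds the blank symbol $\bot$.

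\begin{lemma}\label{lem:basic}
The valid vertices have the following properties.
\begin{enumerate}
\item[(a)] If round $r+3$ has a valid vertex, then there are $g$ vertices of round $r$, called a \emph{core}, that lie in the past of every valid vertex of round $r+3$ or later.
\item[(b)] After an averaging round, the values lie in the convex hull of the previous ones, and their diameter, in any norm, is at most half the previous one.
\item[(c)] Filtering preserves unanimity. In two consecutive filtering rounds, at most one value other than $\bot$ is held. If a valid vertex of the second round holds $c\neq\bot$, then every valid vertex of that round has a parent that holds $c$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:graph}.
\end{IEEEproof}

\subsection{Coin phases}
A \emph{coin phase} consists of $4m$ consecutive rounds. Every vertex of its first round is \emph{live}. A later vertex of the phase is live if the latest earlier live vertex of the same author lies in the past of each of its parents. Thus, whether a vertex is live is determined before its signs are drawn.

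Fix one of the $n$ sign positions, and let $\xi_{i,1},\xi_{i,2},\ldots$ be the signs in that position at the successive live vertices of player $i$. We define the frozen sums
\begin{equation}\label{eq:sums}
S_{i,0}:=0,\qquad S_{i,k}:=S_{i,k-1}+\xi_{i,k}\,1\{S_{i,k-1}^2<\Lambda^3m\}.
\end{equation}
A vertex of the last round of the phase is a \emph{reader}. If its past contains $k_i$ live vertices of player $i$ from this phase, then its \emph{reading} is the pair of vectors $(v,\mu)$ with
\[
v_i:=\kappa S_{i,k_i},\qquad \mu_i:=\kappa^2k_i,\qquad i\in[n].
\]

\begin{lemma}\label{lem:coin}
The past of a valid reader contains all valid live vertices of each player in the phase, except possibly the last one. In particular, the vectors $v$ of two valid readers differ by at most $\kappa$ in each coordinate. Moreover, for every valid reader, $i\in[n]$ and $U\subseteq[n]$,
\begin{equation}\label{eq:reading}
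v_i^2\leq\frac{2\Lambda^3}{n},\qquad 0\leq\mu_i\leq\frac4n,\qquad \sum_{j\in U}\mu_j\geq\frac{|U|-f}{n}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:graph}.
\end{IEEEproof}

\section{Selecting and testing a committee}\label{sec:committee}
\subsection{A relaxation of the set of good players}
For a symmetric matrix $P$, set $d_{ij}:=P_{ii}+P_{jj}-2P_{ij}$. Let $\cP$ be the set of positive semidefinite $n\times n$ matrices with trace $g$ such that
\begin{equation}\label{eq:relax}
\begin{gathered}
P_{ij}\geq P_{ii}+P_{jj}-1\quad\text{for all }i,j,\\
d_{ik}\leq d_{ij}+d_{jk},\qquad d_{ij}+d_{jk}+d_{ik}\leq2\quad\text{for all distinct }i,j,k.
\end{gathered}
\end{equation}
The first line with $i=j$ gives $P_{ii}\leq1$. The set $\cP$ is compact and convex, and it contains $\one_G\one_G^\top$ whenever $|G|=g$. With $p:=g/n\in(2/3,5/6]$, it also contains the positive definite matrix $P^\circ:=p^2\one_{[n]}\one_{[n]}^\top+p(1-p)I$.

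\begin{theorem}\label{thm:committee}
From any $P\in\cP$, one can compute in deterministic polynomial time a set $U\subseteq[n]$, called the \emph{committee} of $P$, such that
\begin{equation}\label{eq:committee}
|U|\geq f+n/\Lambda\qquad\text{and}\qquad P_{ij}\geq1/\Lambda\quad\text{for all }i,j\in U.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:committee}.
\end{IEEEproof}

\subsection{The test matrix}
A committee will be used to break a tie, through the sign of $w+\clip(\zeta)$, where $w\in[-2,2]$ is a bias and $\zeta:=\sum_{i\in U}v_i$. The adversary can make this sign ambiguous only by keeping $w+\clip(\zeta)$ close to zero. We now turn this event into a linear inequality for $P$.

Let $K_{ij}:=1/P_{ij}$ for $i,j\in U$, and $K_{ij}:=0$ otherwise, so that $0\leq K_{ij}\leq\Lambda$. Given $w$ and a reading $(v,\mu)$, set
\begin{equation}\label{eq:ab}
\beta:=-\clip(w),\qquad \alpha:=\max\{1-2|\beta|,0\},
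\end{equation}
and define the \emph{test matrix} $M$ by
\begin{equation}\label{eq:M}
M_{ij}:=K_{ij}\big((\alpha\mu_i+\beta v_i)\,1\{i=j\}-\alpha v_iv_j\big).
\end{equation}

\begin{lemma}\label{lem:test}
If $(v,\mu)$ satisfies \eqref{eq:reading}, then $\|M\|\leq3\Lambda^4$. If also $|w+\clip(\zeta)|\leq2\Lambda^{-3}$, then $\ip PM\geq1/(3\Lambda)$.
\end{lemma}
\begin{IEEEproof}
The matrix $(K_{ij}v_iv_j)$ has Frobenius norm at most $\Lambda|v|^2\leq2\Lambda^4$, and the remaining diagonal matrix has entries of size at most $\Lambda^4$. This proves the first claim. For the second, note that
\[
\ip PM=\alpha\sum_{i\in U}\mu_i-\alpha\zeta^2+\beta\zeta,
\]
where $\sum_{i\in U}\mu_i\geq1/\Lambda$ by \eqref{eq:reading} and \eqref{eq:committee}. Since $\clip$ is odd and $1$-Lipschitz, the hypothesis gives $|\clip(\zeta)-\beta|\leq2\Lambda^{-3}$.

If $|\beta|\geq1/2$, then $\alpha=0$ and $\ip PM=\beta\zeta\geq1/8$. If $|\beta|<1/2$, then $|\zeta|<1$ and $|\zeta-\beta|\leq2\Lambda^{-3}$. The function $z\mapsto\beta z-\alpha z^2$ is $3$-Lipschitz on $[-1,1]$ and equals $2|\beta|^3$ at $z=\beta$. Hence,
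\[
\ip PM\geq\frac\alpha\Lambda+2|\beta|^3-\frac6{\Lambda^3}\geq\frac1{2\Lambda}-\frac6{\Lambda^3}\geq\frac1{3\Lambda},
\]
where the second inequality holds because $\alpha\geq1/2$ or $|\beta|\geq1/4$.
\end{IEEEproof}

\begin{remark}
If the players in $G$ toss fair coins, then $\one_G^\top M\one_G$ is, up to small errors, the final value of a mean-zero martingale. Thus, an ambiguous coin separates $P$ from the unknown matrix $\one_G\one_G^\top$. This does not require the committee to have a good majority among its responsive members.
\end{remark}

\subsection{Accumulating the evidence}
The evidence is stored in a symmetric matrix $X$. With $H(\sigma):=-\tr(\sigma\ln\sigma)$, let
\begin{equation}\label{eq:Phi}
\Phi(X):=\max_{P\in\cP}\big\{H(P/g)-\ip{P/g}{X}\big\},
\end{equation}
and let $P(X)$ be the maximizer, which is unique by strict concavity. The players do not compute $P(X)$ exactly. They run a fixed deterministic algorithm that returns a rational $\hat P(X)\in\cP$ whose objective value is within $\delta$ of the maximum.

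\begin{lemma}\label{lem:potential}
The function $\Phi$ has the following properties.
\begin{enumerate}
\item[(a)] It is convex, $\Phi(0)\leq\ln n$, and $g\Phi(X)\geq-\one_G^\top X\one_G$ whenever $|G|=g$.
\item[(b)] If $L$ is symmetric and $\eta\|L\|\leq1/2$, then $g\Phi(X+\eta L+\eta^2L^2)\leq g\Phi(X)-\eta\ip{P(X)}{L}$.
\item[(c)] If $\|X-X'\|\leq\delta$, then $\|\hat P(X')-P(X)\|_1\leq n\sqrt{6\delta}$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:committee}.
\end{IEEEproof}

\section{Quick agreement}\label{sec:protocol}
It remains to decide whose committee is used. We first explain, as motivation only, why two simpler rules are inadequate.

\subsection{Trusting the likely good players}
One could give player $i$ the weight $\max\{2P_{ii}-1,0\}$, which is continuous in $P$ and therefore needs only approximate agreement. However, suppose that $n=3f+1$, that $f+1$ diagonal entries equal $1$, and that the others equal $1/2$. Then the adversary can silence all but one of the players with positive weight. Theorem \ref{thm:committee} does better by choosing among equally plausible players, and this choice is discontinuous.

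\subsection{Following a leader}
Alternatively, a rotating leader could announce the committee. The adversary would then delay each leader in turn, so that only some players learn its choice in time. On the other hand, if all players make announcements, then $g$ of them reach everyone, by Lemma \ref{lem:basic}(a). The proposed protocol exploits this without knowing which ones they are.

\subsection{The proposed protocol}
Every vertex of round $1$ or later has a \emph{preference} and an evidence matrix $X$. The preference of a vertex of round $1$ is the list of the indices and inputs of its parents. From there on, the protocol is a sequence of \emph{runs}. Each run resets $X$ to $0$, performs $N$ \emph{epochs}, and ends with a decision step. The last round before an epoch is its \emph{opening round}.

Consider an epoch with opening round $r_0$. If the vertex $(j,r_0)$ has evidence matrix $X_j$, then we associate with the \emph{label} $j$ the matrix $P_j:=\hat P(X_j)$ and its committee $U_j$. The epoch is organized on a complete binary tree with leaves $1,\ldots,2^h$ at level $0$ and root at level $h$. For each node of the tree, each vertex will hold either $\bot$ or a label $j$ such that $(j,r_0)$ is in its past.

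\emph{1) Leaves.} After three rounds, a vertex proposes $j$ at leaf $j$ if $(j,r_0)$ is in its past, and $\bot$ otherwise. Two filtering rounds, applied to the proposals, determine what it holds at each leaf.

\emph{2) Matches.} Levels $1,\ldots,h$ are processed in order. The nodes of a level are processed in parallel, each with its own sign position. At a node, a vertex initially votes $+1$ if it holds a label at the left child, and $-1$ otherwise. Then the following \emph{window} is repeated $R$ times.
\begin{itemize}
\item Set $w$ to twice the current vote, and apply $J$ averaging rounds to $w$.
\item Perform a coin phase. A reader that holds a label $j$ at the right child sets $\zeta:=\sum_{i\in U_j}v_i$ and records the test matrix \eqref{eq:M} built from $P_j$, $w$ and its reading. Any other reader sets $\zeta:=0$.
\item The new vote of a reader is $+1$ if $w+\clip(\zeta)>0$, and $-1$ otherwise.
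\end{itemize}
After the last window, a vertex with vote $-1$ proposes what it holds at the right child. A vertex with vote $+1$ proposes the label held at the left child by one of its ancestors at the start of the match. Such an ancestor exists, since otherwise $w=-2$ throughout its past in this match, and the label is unique by Lemma \ref{lem:basic}(c). Two filtering rounds, applied to the proposals, determine what is held at the node.

\emph{3) Updates.} Let $y$ be a vertex of the last round of the match at the root. We call it a \emph{closing vertex}. If it holds a label $j$ at the root, it adopts the preference of $(j,r_0)$.

Give each node $x$ of level $k\geq1$ the weight $\omega_x:=2^{k-h}/h$, so that the weights sum to one. The vertex $y$ \emph{selects} $x$ if it holds a label $j$ at the right child of $x$ and $\ip{P_j}{\bar M_x}\geq0$, where $\bar M_x$ is the mean of the $R$ test matrices that its author recorded at $x$. It then sets
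\begin{equation}\label{eq:L}
L^y:=\sum_{x\text{ selected by }y}\omega_x\bar M_x
\end{equation}
and replaces its evidence matrix $X^y$ by $X^y+\eta L^y+\eta^2(L^y)^2$. The epoch ends with $J$ averaging rounds applied to the evidence matrices.

\emph{4) Decision step.} After the $N$ epochs of a run, two filtering rounds are applied to copies of the preferences. In the second round, a vertex with a parent that holds $c\neq\bot$ adopts $c$ as its preference, and a vertex that itself holds $c\neq\bot$ \emph{decides} $c$. A player outputs the first decision of its own vertices. It creates vertices for one more run, and afterwards only serves the broadcasts of others.

\subsection{Performance of the protocol}
We call a node \emph{solid} if, after its filtering rounds, all valid vertices hold the same label at it. If the root is solid, then all preferences become equal. Otherwise, every closing vertex obtains evidence against its current matrix $P(X^y)$, where $X^y$ denotes the value before the update.

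\begin{proposition}\label{prop:gain}
If the root of an epoch is not solid, then every valid closing vertex $y$ of that epoch satisfies
\[
\ip{P(X^y)}{L^y}\geq10^4\Lambda^{-2}.
\]
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:main}.
\end{IEEEproof}

In contrast, little evidence accumulates against a set of good players. In the next statement, the epochs of all runs are numbered consecutively.

\begin{proposition}\label{prop:loss}
Fix an adversary and a set $G\subseteq[n]$ with $|G|=g$. There are non-negative random variables $W_1,W_2,\ldots$ such that
\begin{equation}\label{eq:mgf}
\Exp\left[\exp\left(\frac{\Lambda^2}{3000}\sum_{e=1}^kW_e\right)\right]\leq2^k\quad\text{for all }k\geq1,
\end{equation}
with the following property. If all members of $G$ are good and complete epoch $e$, then every valid closing vertex $y$ of that epoch satisfies
\begin{equation}\label{eq:loss}
\one_G^\top\big(L^y+\eta(L^y)^2\big)\one_G\leq W_e.
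\end{equation}
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:main}.
\end{IEEEproof}

The exponential bound \eqref{eq:mgf} permits a union bound over all sets $G$, which is how we handle adaptive corruption. Comparing the two propositions through the potential $\Phi$ gives the main result.

\begin{theorem}\label{thm:main}
A run of the proposed protocol has $O(n^2\log^{23}n)$ rounds, and the following hold against every adversary.
\begin{enumerate}
\item[(a)] In every execution, the outputs of the good players are equal and form a correct core set.
\item[(b)] For every integer $s\geq1$, with probability at least $1-e^{-sn}$, all good players decide within $s+1$ runs and create no vertex after run $s+2$.
\item[(c)] The variables of each vertex can be computed in time polynomial in $n$ and the input length.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:main}.
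\end{IEEEproof}

\begin{corollary}
For every $f<n/3$, binary agreement and agreement on a core set can be solved with probability one against an adaptive full-information adversary, with polynomial local computation. The expected latency and the expected number of rounds are $O(n^2\log^{23}n)$, and the good players send $O(n^5\log^{23}n)$ messages in expectation.
\end{corollary}
\begin{IEEEproof}
By Theorem \ref{thm:main}(b), the expected number of runs is $O(1)$. As shown in its proof, no good player stops before the last round in which a good player needs to decide, so Lemma \ref{lem:valid} bounds the latency. A good player joins round $r$ only after some good player has created a vertex in round $r-1$, and each round costs $O(n^3)$ messages.
\end{IEEEproof}

\section{Conclusion and future directions}\label{sec:conclusion}
We have shown that asynchronous agreement against an adaptive full-information adversary takes $\tilde O(n^2)$ rounds at the optimal resilience, where the previous bound was $\tilde O(n^{12})$. The bound is the product of two nearly linear factors: the number of rounds needed to outweigh the tosses that the scheduler can hide, and the number of epochs needed to learn enough about the corrupted players.

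The constants and the power of the logarithm are large, so the result is asymptotic, and reducing them is a natural next step. One source of the logarithms is Theorem \ref{thm:committee}, and another is the repetition of windows that offsets the selection in \eqref{eq:L}. It would also be of interest to reduce the communication, since every round uses $n$ separate reliable broadcasts.

\appendices
\section{Proofs for the communication graph}\label{app:graph}
\begin{IEEEproof}[Proof of Lemma \ref{lem:valid}]
Uniqueness follows from reliable broadcast, since joining an instance late only delays messages. We prove the next two claims by induction on the round. If a good player creates or accepts a vertex of round $r\geq1$, then it has accepted its $g$ parents. By induction all good players accept them, and so join round $r$. Reliable broadcast then delivers the vertex to all of them.

Let $t_r$ be the time by which every good player has accepted the round-$r$ vertices of all good players. By then, all good players have joined all rounds up to $r+1$ and have created their vertices of round $r+1$. Every ancestor of these vertices has been delivered to some good player. Thus $t_{r+1}\leq t_r+O(1)$.
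\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:basic}]
A parent set omits only $f$ indices. Therefore, any $f+1$ valid vertices of a round include a parent of every valid vertex of the next round. In particular, any two parent sets in a round intersect.

(a) Take $g$ valid vertices of round $r+2$. They have $g^2>fn$ parents, counted with multiplicity, so some vertex $z$ of round $r+1$ is a parent of at least $f+1$ of them. Then $z$ is in the past of every valid vertex of round $r+3$, and hence of every later one. The parents of $z$ form a core.

(b) Two parent sets share all but at most $f$ of their $g$ elements. Hence, the two means differ by at most $f/g<1/2$ times the previous diameter.

(c) Preservation of unanimity is immediate. Two vertices of the first round that hold values other than $\bot$ have a common parent, so their values are equal. A value $c\neq\bot$ held in the second round is held by $g$ vertices of the first, and these include a parent of every valid vertex of the second.
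\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:coin}]
Number the rounds of the phase $0,\ldots,4m-1$. Suppose that $(i,r)$ is valid and live, with $r>0$. The preceding live vertex of $i$ lies in the past of $g$ valid vertices of round $r-1$, and hence in the past of every valid vertex of round $r$ or later. This proves the first claim. The first two bounds in \eqref{eq:reading} follow from $|S_{i,k}|<\sqrt{\Lambda^3m}+1$ and $k_i\leq4m$.

For the third, fix a core in each of the rounds $0,4,\ldots,4m-4$. All these cores are in the past of the reader. Suppose that player $i$ appears in those of rounds $r_1<\cdots<r_q$. For $a<q$, the vertex $(i,r_a+4)$ is in the past of $(i,r_q)$, and all its parents have $(i,r_a)$ in their past. So it is live, unless $i$ has a live vertex in one of the rounds $r_a+1,r_a+2,r_a+3$. Counting also $(i,0)$, we get $k_i\geq q$. Each core contains vertices of at least $|U|-f$ members of $U$, so $\sum_{i\in U}k_i\geq m(|U|-f)$.
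\end{IEEEproof}

\section{Proofs for the relaxation}\label{app:committee}
\begin{IEEEproof}[Proof of Theorem \ref{thm:committee}]
Let $A:=\{i:P_{ii}\geq1/2+1/\Lambda\}$. By \eqref{eq:relax}, $P_{ij}\geq2/\Lambda$ for $i,j\in A$. If $|A|\geq f+n/\Lambda$, we take $U:=A$. Suppose from now on that $|A|<f+n/\Lambda$.

1) We first show that most diagonal entries are close to $1$ or to $1/2$. Set $a_i:=1-P_{ii}$ for $i\in A$, and $a_i:=1/2+1/\Lambda-P_{ii}$ otherwise. These numbers are non-negative. Since $\tr P=n-f$ and $3f<n$,
\[
0\leq\sum_ia_i\leq\frac{|A|}2+f-\frac n2+\frac n\Lambda\leq\frac{3n}{2\Lambda}.
\]
It follows that $|A|\geq f-2n/\Lambda$, and that at most $n/20$ indices have $a_i>30/\Lambda$. Let
\[
A_1:=\{i\in A:a_i\leq30/\Lambda\},\qquad A_2:=\{i\notin A:a_i\leq30/\Lambda\}.
\]
Then $P_{ii}\geq1-30/\Lambda$ on $A_1$ and $P_{ii}\geq1/2-29/\Lambda$ on $A_2$. By \eqref{eq:relax}, $P_{ij}\geq1/2-59/\Lambda\geq1/\Lambda$ whenever $i\in A_1$ and $j\in A_1\cup A_2$.

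2) Form a graph on $A_2$ by joining distinct $i,j$ when $P_{ij}<1/\Lambda$. Every edge has $d_{ij}\geq1-60/\Lambda$. Consider an odd cycle $i_0,\ldots,i_{2q}$. The last constraint in \eqref{eq:relax} gives $d_{i_{2b}i_{2b+2}}\leq120/\Lambda$ for $0\leq b<q$. By the triangle inequality,
\[
1-60/\Lambda\leq d_{i_0i_{2q}}\leq120q/\Lambda .
\]
So every odd cycle has length at least $\Lambda/60>2h+1$.

3) We next find an independent set $A_3\subseteq A_2$ with $|A_3|\geq|A_2|/4$. Let $B_r$ be the ball of radius $r$ around the smallest remaining index, in the remaining graph. Take the least $r\geq0$ with $|B_{r+1}|\leq2|B_r|$. Then $|B_r|\geq2^r$, so $r\leq h$. An edge between two elements of $B_r$ at equal distance from the center would create an odd cycle of length at most $2h+1$. Therefore, the even and the odd layers of $B_r$ are two independent sets. The larger one has at least $|B_{r+1}|/4$ elements and no remaining neighbors outside $B_{r+1}$. Add it to $A_3$, delete $B_{r+1}$, and repeat.

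The set $U:=A_1\cup A_3$ satisfies the second condition in \eqref{eq:committee}, and
\[
|U|\geq|A|+\frac{n-|A|}4-\frac n{20}\geq\frac{3f}4+\frac n5-\frac{3n}{2\Lambda}\geq f+\frac n\Lambda,
\]
where the last step uses $f/4<n/12$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:potential}]
Part (a) holds because $\Phi$ is a maximum of affine functions, $0\leq H\leq\ln n$, and $\one_G\one_G^\top\in\cP$.

We use three standard inequalities \cite{Carlen,Watrous}. Let $\sigma,\rho$ be positive semidefinite with trace one, with $\rho$ invertible, let $A,B$ be symmetric, and set $\mathrm{KL}(\sigma\|\rho):=-H(\sigma)-\ip\sigma{\ln\rho}$. The Gibbs, Golden--Thompson and Pinsker inequalities state, respectively, that
\[
H(\sigma)+\ip\sigma A\leq\ln\tr e^A,\qquad \tr e^{A+B}\leq\tr(e^Ae^B),\qquad \mathrm{KL}(\sigma\|\rho)\geq\tfrac12\|\sigma-\rho\|_1^2 .
\]
Let $\rho:=P(X)/g$. This matrix is invertible, since at a singular matrix $H$ has derivative $+\infty$ in the direction of $P^\circ/g$. For $\sigma\in\cP/g$, first-order optimality gives $\ip{\sigma-\rho}{\ln\rho+X}\geq0$, which can be rewritten as
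\begin{equation}\label{eq:pyth}
H(\sigma)-\ip\sigma X\leq\Phi(X)-\mathrm{KL}(\sigma\|\rho).
\end{equation}

(b) Let $B:=\eta L+\eta^2L^2$. By \eqref{eq:pyth} and the first two inequalities above,
\[
H(\sigma)-\ip\sigma{X+B}\leq\Phi(X)+H(\sigma)+\ip\sigma{\ln\rho-B}\leq\Phi(X)+\ln\tr(\rho e^{-B}).
\]
Since $e^{-z-z^2}\leq1-z$ for $|z|\leq1/2$, we have $e^{-B}\preceq I-\eta L$. So the last term is at most $-\eta\ip\rho L$, and we maximize over $\sigma$.

(c) The objectives for $X$ and $X'$ differ by at most $\delta$ on $\cP$. Thus $\hat P(X')$ is within $3\delta$ of optimal for $X$, and \eqref{eq:pyth} gives $\mathrm{KL}(\hat P(X')/g\,\|\,\rho)\leq3\delta$. Pinsker's inequality completes the proof.
\end{IEEEproof}

\section{Proof of the round bound}\label{app:main}
By Lemma \ref{lem:test} and \eqref{eq:L}, we have $\eta\|L^y\|\leq3\Lambda^{-3}\leq1/2$, so an update changes $X^y$ by less than $1$ in norm. By Lemma \ref{lem:basic}(b), the choice of $J$ and induction, the evidence matrices of the valid vertices of an opening round are within $\delta$ of each other. Likewise, in each window the values of $w$ are within $\delta$ of each other after the averaging rounds.

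\begin{IEEEproof}[Proof of Proposition \ref{prop:gain}]
If the votes of the valid vertices in a match are unanimous at some point, then they stay so, because $w=\pm2$ in the next window. Unanimous final votes $+1$ make the node solid, and so do unanimous final votes $-1$ if the right child is solid. In particular, a node with a solid left child is solid.

Call a node \emph{stalled} if it is not solid but its right child is. Let $s_k$ and $q_k$ be the fractions of solid and stalled nodes at level $k$. A node with a solid child is solid or stalled, and such nodes make up a fraction at least $s_{k-1}$ of level $k$. Hence $s_k+q_k\geq s_{k-1}$. By Lemma \ref{lem:basic}(a), $s_0\geq g/2^h>1/3$, whereas $s_h=0$. Therefore,
\begin{equation}\label{eq:stalled}
\sum_{x\text{ stalled}}\omega_x=\frac1h\sum_{k=1}^hq_k\geq\frac1{3h}.
\end{equation}

Let $x$ be stalled, and let $j$ be the label at its right child. In every window at $x$, all valid readers use $U_j$, and both votes occur among them. By Lemma \ref{lem:coin}, their values of $w+\clip(\zeta)$ differ by at most $\delta+n\kappa\leq2\Lambda^{-3}$. One of these values is positive and another is not, so all have absolute value at most $2\Lambda^{-3}$. By Lemma \ref{lem:test}, every valid closing vertex has $\ip{P_j}{\bar M_x}\geq1/(3\Lambda)$, and selects $x$.

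For every other node selected by $y$, the corresponding inner product is non-negative by definition. Finally, $X^y$ and all the matrices $X_j$ are values from the opening round. So, by Lemma \ref{lem:potential}(c), replacing $P_j$ by $P(X^y)$ changes each inner product by at most $3\Lambda^4n\sqrt{6\delta}\leq\Lambda^{-2}$. With \eqref{eq:stalled}, we obtain
\[
\ip{P(X^y)}{L^y}\geq\frac1{9h\Lambda}-\frac1{\Lambda^2}=\left(\frac{10^5}9-1\right)\Lambda^{-2}\geq10^4\Lambda^{-2}.
\]
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition \ref{prop:loss}]
We work with the filtration of the entire execution, in which fixing the parents of a vertex and drawing its signs are separate steps. Let $\tau_r$ be the first step at which a member of $G$ that is not yet corrupted fixes the parents of its round-$r$ vertex, with $\tau_r:=\infty$ if there is none. These stopping times are non-decreasing in $r$. For a $\sigma$-algebra $\cF$, we write $\|V\|_{\cF}\leq c$ if $\Exp[e^{|V|/c}\mid\cF]\leq2$ almost surely.

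\emph{1) A reference process.} Fix a node $x$ and one of its windows, whose coin phase occupies rounds $r,\ldots,r+4m-1$. Consider the view at time $\tau_r$ of the player that defines $\tau_r$. Let $\alpha^*,\beta^*$ be given by \eqref{eq:ab} for its value of $w$. Look at the parents of its vertex in the second filtering round of the right child of $x$. If exactly one label $j$ is held there by these parents, let $K^*$ be the matrix $K$ of $P_j$. Otherwise, let $K^*:=0$. These quantities are $\cF_{\tau_r}$-measurable, and we set them to zero if $\tau_r=\infty$.

Start from $u=\nu=0\in\mathbb{R}^n$. Suppose that, between $\tau_r$ and $\tau_{r+4m}$, a not yet corrupted $i\in G$ draws the sign $\xi$ for node $x$ at a live vertex of this phase, and that its sum \eqref{eq:sums} is not frozen. Then we add $\kappa\xi$ to $u_i$ and $\kappa^2$ to $\nu_i$. Whether a sign is used is known before it is drawn, so each such $\xi$ is fair given the past. Each coordinate is updated at most $4m$ times. From now on, $u$ and $\nu$ denote the final values, and $Z_i$ denotes the largest value of $|(K^*u)_i|$ during the process. Set
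\[
Z^2:=\frac1n\sum_{i=1}^nZ_i^2,\qquad Y:=1+|u|^2+\frac{Z^2}{\Lambda^2},\qquad
D:=\alpha^*\Big(\sum_iK^*_{ii}\nu_i-u^\top K^*u\Big)+\beta^*\sum_iK^*_{ii}u_i .
\]
Let $\bar Y_x$ and $\bar D_x$ be the means of $Y$ and $D$ over the $R$ windows at $x$ in epoch $e$, and define
\[
W_e:=\sum_x\omega_x\big(|\bar D_x|+40\Lambda^{-2}\bar Y_x\big).
\]
These variables are defined in every execution, whether or not members of $G$ are corrupted.

\emph{2) Proof of \eqref{eq:mgf}.} The squared increments of $u_i$ sum to at most $4m\kappa^2=4/n$, and those of $(K^*u)_i$ to at most $4\Lambda^2$. By Lemma \ref{lem:orlicz}(a) and (b),
\[
\|Y\|_{\cF_{\tau_r}}\leq2+24+24=50.
\]
An update of coordinate $i$ changes the expression defining $D$ by $\kappa\xi\,(\beta^*K^*_{ii}-2\alpha^*(K^*u)_i)$, with $u$ evaluated before the update. So $D$ is a sum of fair signs with predictable coefficients, whose squares sum to at most
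\[
\frac4n\sum_{i=1}^n(8Z_i^2+2\Lambda^2)\leq32\Lambda^2Y.
\]
Let $\cF^e:=\cF_{\tau_{r_0+1}}$, where $r_0$ is the opening round of epoch $e$. The $R$ reference processes at $x$ run in successive disjoint time intervals after $\tau_{r_0+1}$. Thus $R\bar D_x$ is also a sum of fair signs with predictable coefficients, and the sum $Q$ of their squares satisfies $\|Q\|_{\cF^e}\leq1600R\Lambda^2$. By Lemma \ref{lem:orlicz}(c),
\[
\|\bar D_x\|_{\cF^e}\leq120\Lambda/\sqrt R=120\Lambda^{-2}.
\]
Since the weights $\omega_x$ sum to one, $\|W_e\|_{\cF^e}\leq(120+2000)\Lambda^{-2}\leq3000\Lambda^{-2}$. As $W_e$ is $\cF^{e+1}$-measurable, \eqref{eq:mgf} follows by successive conditioning.

\emph{3) Proof of \eqref{eq:loss}.} Suppose that all members of $G$ are good and complete epoch $e$. Fix a window at $x$ and a valid reader that holds a label at the right child of $x$. Let $K,\alpha,\beta,v,\mu,M$ be its quantities, and let $v_G$ be $v$ with the coordinates outside $G$ set to zero.

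By Lemma \ref{lem:basic}(c), $K=K^*$. Also, $|\beta-\beta^*|\leq\delta$ and $|\alpha-\alpha^*|\leq2\delta$. The player that defines $\tau_{r+4m}$ has created a valid reader before that time. So, by Lemma \ref{lem:coin}, the reference process covers all live vertices of each $i\in G$ except possibly the last one, and the same is true of our reader. If the reference sum of $i$ is frozen, then $u_i^2\geq\Lambda^3/n$, and so $\mu_i\leq4\Lambda^{-3}u_i^2$. Otherwise, $\mu_i\leq\nu_i+\kappa^2$. Hence,
\begin{equation}\label{eq:compare}
|v_i-u_i|\leq\kappa,\qquad \mu_i\leq\nu_i+\kappa^2+4\Lambda^{-3}u_i^2\qquad\text{for all }i\in G.
\end{equation}
We compare $D$ with
\[
\one_G^\top M\one_G=\alpha\Big(\sum_{i\in G}K_{ii}\mu_i-v_G^\top Kv_G\Big)+\beta\sum_{i\in G}K_{ii}v_i .
\]
By \eqref{eq:reading}, replacing $\alpha,\beta$ with $\alpha^*,\beta^*$ changes this by at most $2\delta\Lambda(4+2n\Lambda^3)+\delta\Lambda\sqrt{2n\Lambda^3}\leq\Lambda^{-2}$. By \eqref{eq:compare} and $n\kappa=\Lambda^{-3}$,
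\begin{gather*}
\sum_{i\in G}K_{ii}(\mu_i-\nu_i)\leq\Lambda^{-5}+4\Lambda^{-2}|u|^2,\qquad
\Big|\sum_{i\in G}K_{ii}(v_i-u_i)\Big|\leq\Lambda^{-2},\\
|v_G^\top Kv_G-u^\top Ku|\leq2\kappa\sum_iZ_i+\Lambda(n\kappa)^2\leq2\Lambda^{-3}Z+\Lambda^{-5}.
\end{gather*}
Using $0\leq\alpha^*\leq1$, $|\beta^*|\leq1$ and $2Z/\Lambda\leq1+Z^2/\Lambda^2$, we conclude that
\begin{equation}\label{eq:first}
\one_G^\top M\one_G\leq D+4\Lambda^{-2}Y.
\end{equation}

Next, $(M\one_G)_i=1\{i\in G\}K_{ii}(\alpha\mu_i+\beta v_i)-\alpha v_i(Kv_G)_i$, and $|Kv_G|\leq\sqrt n\,(Z+\Lambda^{-2})$. The bounds \eqref{eq:reading}, which also hold for corrupted players, give
\[
|M\one_G|\leq\Lambda(|\mu|+|v|)+\sqrt{2\Lambda^3}\,(Z+\Lambda^{-2})\leq\sqrt{2\Lambda^3}\,(Z+3\Lambda),
\]
and therefore
\begin{equation}\label{eq:second}
\eta|M\one_G|^2\leq4\Lambda^{-4}(Z^2+9\Lambda^2)\leq36\Lambda^{-2}Y.
\end{equation}
The matrix $L^y$ is a convex combination of such test matrices and the zero matrix, and it includes either all or none of the $R$ windows at each node. Since $\one_G^\top(L^y)^2\one_G=|L^y\one_G|^2$ is convex in $L^y$, inequalities \eqref{eq:first} and \eqref{eq:second} yield
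\[
\one_G^\top\big(L^y+\eta(L^y)^2\big)\one_G\leq\sum_{x\text{ selected by }y}\omega_x\big(\bar D_x+40\Lambda^{-2}\bar Y_x\big)\leq W_e .
\]
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
A run has $N\big(5+h(R(J+4m)+2)+J\big)+2=O(n^2\log^{23}n)$ rounds.

(a) Every preference of a valid vertex is a copy of the preference of a valid vertex of round $1$, and so is a correct core set. Suppose that run $k$ is the first in which a valid vertex decides, and that it decides $c$. By Lemma \ref{lem:basic}(c), no valid vertex of that round decides differently, and all of them adopt $c$. From then on, preferences are copied only from vertices of that round or later. Thus $c$ is the only possible later decision, and every valid vertex at the end of run $k+1$ decides it. No good player stops before the end of run $k+1$, so all good players get there and decide. They create no vertex after run $k+2$.

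(b) By the above, it suffices to bound the probability that no valid vertex decides in the first $s$ runs. On this event, all good players complete these runs. No epoch in them has a solid root, since that would make the preferences unanimous and lead to a decision in the same run. Let $G$ be a set of $g$ good players, and let $W_e$ be its variables from Proposition \ref{prop:loss}.

Fix one of these runs, and number its epochs $1,\ldots,N$. Let $\cX_e$ be the set of evidence matrices of the valid vertices at the end of epoch $e$, with $\cX_0=\{0\}$. Every element of $\cX_e$ is a convex combination of matrices $X^y+\eta L^y+\eta^2(L^y)^2$ with $X^y\in\cX_{e-1}$. By convexity of $\Phi$, Lemma \ref{lem:potential}(b) and Proposition \ref{prop:gain},
\[
\max_{X\in\cX_e}g\Phi(X)\leq\max_{X\in\cX_{e-1}}g\Phi(X)-10^4\eta\Lambda^{-2}.
\]
By \eqref{eq:loss},
\[
\max_{X\in\cX_e}\one_G^\top X\one_G\leq\max_{X\in\cX_{e-1}}\one_G^\top X\one_G+\eta W_e .
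\]
Applying Lemma \ref{lem:potential}(a) to any $X\in\cX_N$, we get
\[
-\eta\sum_{e=1}^NW_e\leq g\Phi(X)\leq g\ln n-10^4\eta N\Lambda^{-2}.
\]
Since $g\ln n\leq n\Lambda=\eta N\Lambda^{-2}$, it follows that $\sum_{e=1}^NW_e\geq9000N\Lambda^{-2}$.

Summing over the $s$ runs, we see that some set $G$ of size $g$ satisfies $\frac{\Lambda^2}{3000}\sum_{e=1}^{sN}W_e\geq3sN$. By \eqref{eq:mgf}, Markov's inequality and a union bound over $G$, this has probability at most
\[
2^n(2e^{-3})^{sN}\leq2^ne^{-2sN}\leq e^{-sn}.
\]

(c) Only the computation of $\hat P(X)$ and the sizes of the numbers need comment. We have $\|X\|\leq N$, and we first round $X$ to within $\delta/4$ in operator norm, using $O(\log n)$ bits per entry. Within the hyperplane $\tr P=g$, the set $\cP$ has radius $O(n)$, contains a ball of constant radius around $P^\circ$, and has a polynomial-time separation oracle. Shrinking $\cP$ toward $P^\circ$ by an inverse-polynomial amount changes the optimum by less than $\delta/4$. It also makes the concave objective Lipschitz, with a polynomial constant, on a neighborhood of the shrunken set that lies inside $\cP$. The ellipsoid method \cite{GLS} therefore returns a suitable rational $\hat P(X)\in\cP$ in deterministic polynomial time, with a size bounded by a fixed polynomial in $n$.

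All other numerical variables are polynomially bounded rationals. Within a run, they have a common denominator formed from the parameters \eqref{eq:param}, a polynomial power of $g$, and the squared numerators of the nonzero entries of at most $nN$ matrices $P_j$. This denominator has polynomially many bits, and $X$ is reset in each run.
\end{IEEEproof}

\section{Supporting lemma}
\begin{lemma}\label{lem:orlicz}
Let $V_k=\sum_{q\leq k}a_q\xi_q$, $0\leq k\leq\ell$, where, along a filtration whose initial $\sigma$-algebra contains $\cF$, the $a_q$ are bounded and predictable and the $\xi_q$ are conditionally fair signs. Let $Q:=\sum_{q\leq\ell}a_q^2$.
\begin{enumerate}
\item[(a)] If $\|A\|_\cF\leq a$ and $\|B\|_\cF\leq b$, then $\|A+B\|_\cF\leq a+b$. Such bounds remain true when $\cF$ is replaced by a smaller $\sigma$-algebra.
\item[(b)] If $Q\leq c$ almost surely, then $\|\max_kV_k^2\|_\cF\leq6c$.
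\item[(c)] If $\|Q\|_\cF\leq c$, then $\|V_\ell\|_\cF\leq3\sqrt c$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Part (a) follows from convexity of the exponential and the tower property. In the rest of the proof, all expectations are conditional on $\cF$. Since $\cosh z\leq e^{z^2/2}$, the process $\exp(\lambda V_k-\lambda^2\sum_{q\leq k}a_q^2/2)$ is a supermartingale for every real $\lambda$.

(b) The maximal inequality for non-negative supermartingales shows that $\max_kV_k^2\geq6ct$ has probability at most $2e^{-3t}$. Hence $\Exp[\exp(\max_kV_k^2/(6c))]\leq1+\int_0^\infty2e^{-2t}\,dt=2$.

(c) Let $\lambda:=2/(3\sqrt c)$, so that $2\lambda^2\leq1/c$. By the Cauchy--Schwarz inequality,
\[
\Exp[e^{\pm\lambda V_\ell}]\leq\Exp[e^{\pm2\lambda V_\ell-2\lambda^2Q}]^{1/2}\,\Exp[e^{2\lambda^2Q}]^{1/2}\leq\sqrt2 .
\]
Thus $\Exp[e^{\lambda|V_\ell|}]\leq4$, and Jensen's inequality gives $\Exp[e^{\lambda|V_\ell|/2}]\leq2$.
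\end{IEEEproof}

\end{document}
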